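# A local proof of arithmetic transfer at maximal parahoric level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a purely local proof of the arithmetic transfer theorem of Luo–Mihatsch–Zhang, for all vertex lattices and all $p$-adic fields ($p$ odd). We compute the Fourier transform of Kudla–Rapoport divisors along vertical curves and along CM points. The resulting functional equation is also satisfied by the derivatives of orbital integrals, and an uncertainty principle finishes the proof. The arithmetic fundamental lemma is not assumed; it is obtained as a special case.

## 1. Introduction

This article reproves the main theorem of [LMZ] without leaving the Rapoport–Zink space on which it is stated.

Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, $p>2$. Let $\pi$ be a uniformizer of $F_0$ and $q$ its residue cardinality. Let $L$ be a vertex lattice of type $t$ in a hermitian space $V$ of dimension $n$, and let $\mathbb V$ be the other hermitian space of that dimension. The remaining notation is recalled in §2.

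**Theorem 1.1** ([LMZ, Theorem 1.6]). *Let $(g,u)\in \mathrm U(\mathbb V)\times\mathbb V$ be regular semi-simple and match $(\gamma,u_1,u_2)$. Then*
$$\partial\mathrm{Orb}((\gamma,u_1,u_2),f_L)=-\widetilde{\mathrm{Int}}{}^{\mathcal Z}(g,u)\log q,$$
$$\partial\mathrm{Orb}((\gamma,u_1,u_2),f_{L^\vee})=-(-1)^t\,\widetilde{\mathrm{Int}}{}^{\mathcal Y}(g,u)\log q.$$

The case $t=0$ is the arithmetic fundamental lemma, proved by W. Zhang [WZ2], Mihatsch–Zhang [MZ] and Z. Zhang [ZZ]. Z. Zhang conjectured the general statement and proved it for $F_0/\mathbb Q_p$ unramified. All these proofs are global. They use integral models of Shimura varieties, modularity of generating series, Green functions and a relative trace formula. The proof in [LMZ] also needs a comparison of absolute and relative Rapoport–Zink spaces. We use none of these tools, and the ramification of $F_0$ plays no role. The comparison theorems of [LMZ] have other applications and are not reproved here.

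### 1.1. Overview of results

Fix $g$ with separable characteristic polynomial and let $u$ vary. For a pair $\Psi=(\Psi^{\mathcal Z},\Psi^{\mathcal Y})$ of locally integrable functions on $\mathbb V$, define the *defect*
$$\delta(\Psi):=\Psi^{\mathcal Z}+q^{-t}\,\widehat{\Psi^{\mathcal Y}}.$$
The derived fixed locus of $g$ is a sum of vertical curves and CM points. We compute three defects.

(R1) The intersection numbers of a vertical curve with $\mathcal Z(u)$ and $\mathcal Y(u)$ have defect zero (Theorem 3.3). The proof is linear algebra on the curve.

(R2) For a CM point, the defect is an explicit integral over its Tate module (Theorem 4.5). The key fact is that the intersection number with $\mathcal Z(u)$ is a truncated valuation on a one-dimensional $p$-divisible group.

(R3) The defect of the derived orbital integrals is the sum of these integrals (Proposition 5.1). This comes from differentiating Tate's local functional equation.

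Thus the difference of the two sides of Theorem 1.1 has defect zero. Induction on $n$ restricts its support, which forces it to vanish.

### 1.2. Relation to earlier work

The combination of induction and an uncertainty principle is Beuzart-Plessis's proof of the Jacquet–Rallis fundamental lemma [BP], extended to parahoric level in [ZZ]. Li–Zhang [LZ] used such a principle for intersection numbers in their proof of the Kudla–Rapoport conjecture. The reduction of dimension in §2.3 is due to W. Zhang [WZ2] and Z. Zhang [ZZ]; we include a proof. Statement (R1) is the local modularity conjectured in [ZZ]. It was known for $t=0$ through the Tate conjecture for certain Deligne–Lusztig varieties [LZ], and in further special cases [ZZ, CHZ]. The undifferentiated form of (R3) is the compatibility of transfer with the Fourier transform [WZ1].

To our knowledge, (R2) and the general case of (R1) are new. Multiplicities at CM points with maximal order were computed by Howard [Ho], following Gross. Integral formulas for CM cycles in the Lubin–Tate tower are due to Q. Li [Li]. The extension space of §4.2 is a fiber of a parabolic Rapoport–Zink space of the kind studied by Mantovan [Ma].

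### 1.3. Structure of the article

In §2 we define both sides and reduce the dimension. Vertical curves are treated in §3, and CM points in §4. Orbital integrals and the proof of Theorem 1.1 occupy §5. The main quoted inputs are listed as (G1)–(G3) in §2.1 and (H1)–(H4) in §4.1.

*Notation.* Let $\breve F$ be the completed maximal unramified extension of $F$, with residue field $\mathbb F$. Let $C$ be its completed algebraic closure, with $v(\pi)=1$. The index $[\Lambda':\Lambda]$ of lattices is a length. Fix a character $\psi$ of $F_0$ of conductor $O_{F_0}$. Fourier transforms on hermitian spaces use $\psi(\mathrm{tr}_{F/F_0}(x,y))$ and the self-dual measure, so that $\widehat{1_\Lambda}=q^{-[\Lambda^\vee:\Lambda]}1_{\Lambda^\vee}$. Locally integrable functions are transformed as distributions. The symbol $?$ stands for $\mathcal Z$ or $\mathcal Y$.

## 2. The two sides

### 2.1. Intersection numbers

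A *module of signature $(r,s)$* over a $\mathrm{Spf}\,O_{\breve F}$-scheme is a strict $p$-divisible $O_{F_0}$-module $X$ of height $2(r+s)$ with $O_F$-action, such that $\mathrm{Lie}(X)_0$ and $\mathrm{Lie}(X)_1$ have ranks $r$ and $s$. Here $O_F$ acts on the summand with subscript $0$ by the structure map, and on the other by its conjugate. The Faltings dual $X^\vee$ [Fa], with conjugated action, has the same signature. Homomorphisms of modules are $O_F$-linear. We freely use Dieudonné and Grothendieck–Messing theory for strict modules [ACZ], and write $\mathcal D(X)$ for the relative covariant crystal.

The space $\mathcal N=\mathcal N_n^{[t]}$ parametrizes modules $X$ of signature $(n-1,1)$ with a polarization $\lambda$ and a framing by a fixed supersingular polarized module $\mathbb X$. The kernel of $\lambda$ must lie in $X[\pi]$ and have order $q^{2t}$. Let $\mathcal E/O_{\breve F}$ be the principally polarized module of signature $(1,0)$. Then $\mathbb V=\mathrm{Hom}^0(\mathcal E_{\mathbb F},\mathbb X)$, with form $(x,y)=y^*x$. The locus where $u:\mathcal E\to X$ is a homomorphism is $\mathcal Z(u)$. The same locus for $X^\vee$, framed through $\lambda$, is $\mathcal Y(u)$.

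Put $\mathcal L=\mathcal Hom(\mathrm{Lie}(X)_1,\mathrm{Lie}(X^\vee)_1)$. The maps $\lambda$ and $\pi\lambda^{-1}$ give sections $\kappa$ of $\mathcal L$ and $\kappa'$ of $\mathcal L^{-1}$. We recall from [ZZ, §5]:

(G1) $\mathcal N$ is regular of dimension $n$. It is semi-stable with equation $\kappa\kappa'=\pi$ where both sections vanish, and formally smooth elsewhere. The blow-up of $\mathcal N\times\mathcal N$ along $\{\kappa=0\}\times\{\kappa=0\}$ is regular.

(G2) For $u\neq0$, both $\mathcal Z(u)$ and $\mathcal Y(u)$ are Cartier divisors.

Let $P$ be the space of pairs $(z_1,z_2)\in\mathcal N\times\mathcal N$ with an isomorphism $\mathcal L_{z_1}\cong\mathcal L_{z_2}$ respecting $\kappa$ and $\kappa'$. By (G1) it is formally smooth over $\mathcal N$, hence flat. It is therefore the open part of the blow-up on which the two pullbacks of $\kappa$ generate the same ideal. It contains the lifts $\widetilde\Gamma_g$ and $\widetilde\Delta\cong\mathcal N$ of the graph of $g$ and the diagonal. Set $\mathrm{CM}(g)=\widetilde\Gamma_g\cap\widetilde\Delta$ and
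$$\widetilde{\mathrm{Int}}{}^{?}(g,u)=\chi\big((\mathcal O_{\widetilde\Gamma_g}\otimes^{\mathbb L}_{\mathcal O_P}\mathcal O_{\widetilde\Delta})\otimes^{\mathbb L}_{\mathcal O_{\mathcal N}}\mathcal O_{?(u)}\big).$$
The pair $(g,u)$ is *regular semi-simple* if the $g^ju$ span the space.

(G3) For such pairs, $\mathrm{CM}(g)\,\cap\,?(u)$ is a proper scheme [ZZ, Proposition 6.2]. The number $\widetilde{\mathrm{Int}}{}^?(g,u)$ is locally constant in $(g,u)$ ([Mi, Theorem 1.2] and [ZZ, Remark 6.16]).

### 2.2. Orbital integrals

An orthogonal basis of $L$ spans $O_{F_0}$-forms $L_0\subseteq L_0^\vee$ of $L\subseteq L^\vee$ inside an $F_0$-form $V_0$ of $V$. Consider triples with $\gamma\in\mathrm{GL}(V)$, $\gamma\bar\gamma=1$, $u_1\in V_0$ and $u_2\in V_0^*$. The function $f_L$ is the indicator of the conditions that $\gamma$ stabilizes $L$ and $L^\vee$, that $u_1\in L_0$, and that $u_2(L_0^\vee)\subseteq O_{F_0}$. For $f_{L^\vee}$, interchange $L_0$ and $L_0^\vee$. Then $\partial\mathrm{Orb}$ is the derivative at $s=0$ of
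$$(-1)^{v(\det(\gamma^ju_1)_{0\le j<n})}\int_{\mathrm{GL}(V_0)}f(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,(-q^{-s})^{v(\det h)}\,dh,\tag{2.1}$$
where the stabilizer of $(L_0,L_0^\vee)$ has volume one.

We rewrite this as a lattice count. Let $(g,u)$ be regular semi-simple in any hermitian space $W$ of dimension $n$. Put $R=O_F[g,g^{-1}]$, and let $\sigma_u$ be the conjugate-linear involution with $\sigma_u(g^ju)=g^{-j}u$. A *chain* is a pair of lattices $\Lambda\subseteq\Lambda'\subseteq\pi^{-1}\Lambda$, stable under $g$ and $\sigma_u$, with $[\Lambda':\Lambda]=t$. Summing over chains, define
$$O_s^{\mathcal Z}(g,u)=\sum_{u\in\Lambda,\ \Lambda'\subseteq(Ru)^\vee}(-q^s)^{[\Lambda:Ru]},\qquad O_s^{\mathcal Y}(g,u)=\sum_{u\in\Lambda',\ \Lambda\subseteq(Ru)^\vee}(-q^s)^{[\Lambda':Ru]},$$
$$D^?=-\frac1{\log q}\,\frac d{ds}\Big|_{s=0}O^?_s.$$
Let $N^{\mathcal Z}(g,u)$, resp. $N^{\mathcal Y}(g,u)$, be the number of $g$-stable vertex lattices $T\subset W$ of type $t$ with $u\in T$, resp. $u\in T^\vee$. Both vanish for $W=\mathbb V$.

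**Theorem 2.1.** *For all regular semi-simple $(g,u)$:*

1. $O_0^?(g,u)=N^?(g,u)$.
2. *If $W=\mathbb V$, then* $D^?(g,u)=\widetilde{\mathrm{Int}}{}^?(g,u)$.

Part (1) is the transfer theorem of [ZZ], which the induction reproves along the way.

Theorem 2.1 implies Theorem 1.1. Indeed, matching means that $\gamma^ju_1\mapsto g^ju$ defines an isomorphism $V\cong\mathbb V$ of vector spaces carrying $(\gamma,u_1,u_2)$ to $(g,u,(-,u))$. It carries conjugation to $\sigma_u$. Writing $(\Lambda,\Lambda')=h(L,L^\vee)$ turns (2.1) into $O_s^{\mathcal Z}$ for $f_L$ and into $(-1)^tO_s^{\mathcal Y}$ for $f_{L^\vee}$, up to a power of $q^s$. By (1), that power does not affect the derivative.

**Remark 2.2.** Scaling the form by $\pm\pi$ and replacing $t$ by $n-t$ turns every $\mathcal Y$-quantity into the corresponding $\mathcal Z$-quantity. On lattices, use $(\Lambda,\Lambda')\mapsto(\Lambda',\pi^{-1}\Lambda)$ and $T\mapsto T^\vee$. On $\mathcal N$, use $X\mapsto X^\vee$, which interchanges $\kappa$ and $\kappa'$ and so preserves $P$.

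### 2.3. Reduction of the dimension

For $n=0$, Theorem 2.1 (1) reads $1=1$ and (2) is vacuous.

**Proposition 2.3.** *Assume Theorem 2.1 in dimension $n-1$. Then it holds in dimension $n$ for $\mathcal Z$ if $v((u,u))\le0$, and for $\mathcal Y$ if $v((u,u))\le-1$.*

*Proof.* By Remark 2.2, it suffices to treat $\mathcal Z$. All quantities vanish unless $Ru$ is an integral lattice. So we may assume that it is, and that $(u,u)=1$. If $t=n$, all quantities again vanish, so let $t<n$. Put $d=(gu,u)\in O_F$. Replacing $g$ by $-g$ changes nothing, so we may assume that $1-d$ is a unit.

Write $W=W^\flat\oplus Fu$ orthogonally, and $gu=b+du$, $g^{-1}u=u^\flat+\bar du$. For $x\in W^\flat$ put
$$a(x)=\frac{(x,u^\flat)}{1-d},\qquad g^\flat x=gx+a(x)(gu-u)\in W^\flat.\tag{2.2}$$
Then $g(x+a(x)u)=g^\flat x+a(x)u$, so $g^\flat$ is unitary. Moreover $g^\flat u^\flat=\frac{1-\bar d}{1-d}\,b$.

Let $R^\flat=O_F[(g^\flat)^{\pm1}]$. By (2.2), $g^\flat$ preserves $Ru\cap W^\flat$, and $g$ preserves $R^\flat u^\flat\oplus O_Fu$. Hence $Ru=R^\flat u^\flat\oplus O_Fu$. In particular $(g^\flat,u^\flat)$ is regular semi-simple, and
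$$(Ru)^\vee/Ru=(R^\flat u^\flat)^\vee/R^\flat u^\flat,$$
compatibly with the hermitian forms and the actions of $g$ and $g^\flat$. This module is cyclic, because the monogenic order $R$ is Gorenstein. A submodule is therefore $\sigma_u$-stable exactly when the corresponding ideal is stable under the adjoint involution, and likewise for $\sigma_{u^\flat}$. So $(g,u)$ and $(g^\flat,u^\flat)$ have the same $O_s^{\mathcal Z}$ and the same $N^{\mathcal Z}$.

Now let $W=\mathbb V$. Over $\mathcal Z(u)$, the idempotent $uu^*$ splits $X=X^\flat\times\mathcal E$, so $\mathcal Z(u)=\mathcal N_{n-1}^{[t]}$. Since $\mathrm{Lie}(\mathcal E)_1=0$, this identification respects $(\mathcal L,\kappa,\kappa')$. Thus $P^\flat\subset P$ is cut out by the two pullbacks of $\mathcal Z(u)$.

On $\widetilde\Gamma_g$, these two equations cut out $\mathcal Z(u)\cap\mathcal Z(g^{-1}u)=\mathcal Z^\flat(u^\flat)$, which has codimension two. So $\widetilde\Gamma_g$ and $P^\flat$ are Tor-independent. On their intersection, $g$ is an isomorphism $X_1^\flat\times\mathcal E\to X_2^\flat\times\mathcal E$. Then $g^\flat$ is the upper left block of $g$ plus a homomorphism factoring through $\mathcal E$. Having height zero, it is an isomorphism $X_1^\flat\to X_2^\flat$, and it agrees with $g$ on $\mathcal L$. Hence
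$$\mathcal O_{\widetilde\Gamma_g}\otimes^{\mathbb L}_{\mathcal O_P}\mathcal O_{P^\flat}=\mathcal O_{\widetilde\Gamma_{g^\flat}(\mathcal Z^\flat(u^\flat))}.$$
Intersecting with $\widetilde\Delta^\flat=\widetilde\Delta(\mathcal Z(u))$ gives $\widetilde{\mathrm{Int}}{}^{\mathcal Z}(g,u)=\widetilde{\mathrm{Int}}{}^{\mathcal Z}(g^\flat,u^\flat)$. ∎

## 3. Vertical curves

### 3.1. Dieudonné lattices

Let $X$ be a framed module of signature $(n-1,1)$ over an algebraically closed field $k\supseteq\mathbb F$. Let $M\subset N$ be its Dieudonné module and isocrystal over the $O_{F_0}$-Witt vectors $\mathrm W(k)$, whose Frobenius is $\sigma$. The Dieudonné module of $\mathcal E$ has a basis $\mathbf e_0,\mathbf e_1$ with $\mathbf F\mathbf e_0=\mathbf V\mathbf e_0=\mathbf e_1$. Put $\tau=\mathbf F\mathbf V^{-1}$. Then $u\mapsto u(\mathbf e_1)$ identifies $\mathbb V$ with $N_1^{\tau=1}$. For a lattice $\Lambda\subset\mathbb V$, let $\Lambda_k$ be its $\mathrm W(k)$-span.

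Set $A=\mathbf VM_0$ and $B=M_1$. By the signature condition, both $A$ and $\tau A$ have colength one in $B$, and $B/A=\mathrm{Lie}(X)_1$. Define
$$\Lambda^-=A\cap\mathbb V=\mathrm{Hom}(\mathcal E,X),\qquad\Lambda^+=\text{the smallest lattice in }\mathbb V\text{ with }\Lambda^+_k\supseteq B.$$
There are isogenies $\Lambda^-\otimes\mathcal E\to X\to\Lambda^+\otimes\mathcal E$.

The polarization gives a form $\langle x,\mathbf V^{-1}y\rangle$ on $N_1$. It is $\sigma$-linear in $y$ and extends the hermitian form up to a unit. Taking right duals, we have
$$A(X^\vee)=B^\vee,\qquad B(X^\vee)=(\tau A)^\vee,\qquad\Lambda^\pm(X^\vee)=(\Lambda^\mp)^\vee.\tag{3.1}$$
For a point of $\mathcal N$ we have $[B(X^\vee):B]=t$, and therefore
$$[(\Lambda^-)^\vee:\Lambda^-]=t+1+2[A:\Lambda_k^-].\tag{3.2}$$

**Lemma 3.1.** *The quotient $U=\Lambda^+/\Lambda^-$ is nonzero and killed by $\pi$. If $d=\dim U$, there is $b\in B/\Lambda^-_k$ such that $b,\tau b,\dots,\tau^{d-1}b$ is a basis of $U\otimes k$.*

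*Proof.* If $A\ne\tau A$, then $B=A+\tau A$. Replace $(A,B)$ by $(A\cap\tau A,\tau A)$. This preserves the colength conditions and $\Lambda^\pm$, and it shrinks both lattices. After finitely many steps, $A=\Lambda_k^-$ and $B=A+\mathrm W(k)b$ with $\pi b\in A$. The $\tau^jb$ then generate $\Lambda_k^+/\Lambda_k^-$. ∎

### 3.2. Local modularity

Let $S/\mathbb F$ be a smooth connected projective curve and $U$ a finite $\mathbb F_{q^2}$-vector space. Let $\mathcal A\subset\mathcal B\subseteq U\otimes\mathcal O_S$ be subbundles of ranks $a$ and $a+1$ with $\tau\mathcal A\subset\mathcal B$, where $\tau$ is pullback by the $q^2$-Frobenius. Assume that generically no nonzero $u\in U$ lies in $\mathcal A$, and no nonzero $w\in U^*$ kills $\mathcal B$. For nonzero $u$ and $w$, put
$$\alpha(u)=\sum_{x\in S}\mathrm{ord}_x(u\bmod\mathcal A),\qquad\beta(w)=\sum_{x\in S}\mathrm{ord}_x(w|_{\mathcal B}).$$
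Put $\alpha(0)=\deg(\mathcal B/\mathcal A)$ and $\beta(0)=-\deg(\mathcal B/\tau\mathcal A)$.

**Lemma 3.2.** *For the Fourier transform on $U$ with counting measure, $\widehat\alpha=-q^{2a}\beta$.*

*Proof.* If $a=0$, then $\alpha=\deg(\mathcal B)1_{\{0\}}$ and $\beta=-\deg\mathcal B$, and the claim holds.

Let $a>0$. The map $\tau\mathcal A\to\mathcal B/\mathcal A$ is nonzero; let $\mathcal A_1$ be its kernel. The pair $(\mathcal A_1,\tau\mathcal A)$ satisfies our assumptions and defines functions $\alpha_1,\beta_1$. Let $\mu_x$ be the vanishing order of the map at $x$. If $\mu_x>0$, then the fiber $\mathcal A(x)$ is $\tau$-stable, so it comes from a subspace $U_x\subset U$ of dimension $a$. We claim that
$$\alpha=\alpha_1+\sum_x\mu_x1_{U_x},\qquad\beta=q^{-2}\beta_1-\sum_x\mu_x1_{U_x^\perp}.\tag{3.3}$$
At $0$, both identities say that $\sum\mu_x=\deg(\mathcal B/\mathcal A)-\deg(\tau\mathcal A/\mathcal A_1)$.

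Away from $0$ we check them point by point. Near $x$, choose a basis $b,b'$ of $\mathcal B$ modulo $\mathcal A_1$ such that $b$ generates $\mathcal A/\mathcal A_1$ and $b+cb'$ generates $\tau\mathcal A/\mathcal A_1$. Then $\mathrm{ord}_x(c)=\mu_x$.

Let $r=\mathrm{ord}_x(u\bmod\mathcal A)$. If $r=0$, the order modulo $\mathcal A_1$ is also $0$. If $r>0$, then $u=\tau u$ lies in $\tau\mathcal A$ to order $q^2r>r$. To that order, $u\equiv y(b+cb')$ modulo $\mathcal A_1$, with $\mathrm{ord}_x(yc)=r$. So $\mathrm{ord}_x(u\bmod\mathcal A_1)=r-\mu_x$.

Next let $r=\mathrm{ord}_x(w|_{\mathcal A})=q^{-2}\,\mathrm{ord}_x(w|_{\tau\mathcal A})$. If $r=0$, the order on $\mathcal B$ is also $0$. If $r>0$, then $w$ vanishes to order greater than $r$ on $\mathcal A_1$ and on $b+cb'$. So $w(b)$ has order $r$ and $w(b')$ has order $r-\mu_x$. This proves (3.3).

Since $\widehat{1_{U_x}}=q^{2a}1_{U_x^\perp}$, the lemma follows by induction. ∎

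**Theorem 3.3.** *For a morphism $S\to\mathcal N$, put $m_S^?(u)=\deg\mathcal O(?(u))|_S$. These functions extend to Schwartz functions on $\mathbb V$, and $\delta(m_S)=0$.*

*Proof.* Take $\Lambda^\pm$ and $U$ at the geometric generic point of $S$. The isogenies $\Lambda^-\otimes\mathcal E\to X\to\Lambda^+\otimes\mathcal E$ extend over $S$, since being a homomorphism is a closed condition. They give maps
$$\Lambda^-\otimes\mathcal O_S\longrightarrow\mathcal D(X)_1\longrightarrow U\otimes\mathcal O_S.$$
At each geometric point this sequence is exact and the second map has image $B/\Lambda_k^-$. So the ranks are constant. The images of $\mathcal D(X)_1$ and of its Hodge filtration are thus subbundles $\mathcal B\supset\mathcal A$ as in Lemma 3.2, and $\mathcal B/\mathcal A=\mathrm{Lie}(X)_1$.

We claim that $m_S^{\mathcal Z}$ is $\alpha$, extended by zero outside $\Lambda^+$. By Grothendieck–Messing theory, the obstruction to lifting $u$ over a square-zero thickening is the image of $\mathcal D(u)(\mathbf e_1)$ in $\mathrm{Lie}(X)_1$. There are three cases.

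- If $u\notin\Lambda^+$, then $S$ does not meet $\mathcal Z(u)$.
- If $u\in\Lambda^-$, then $S$ maps into $\mathcal Z(u)$. The obstruction identifies the normal bundle of $\mathcal Z(u)$ with $\mathrm{Lie}(X)_1$, so the degree is $\alpha(0)$.
- Otherwise let $\bar u\ne0$ be the class of $u$ in $U$. The subschemes $\mathcal Z(u)\cap S$ and $\{\bar u\in\mathcal A\}$ have the same points. Suppose that $u$ lifts modulo $\mathfrak m_x^j$, with $j\geq1$. Modulo $\mathfrak m_x^{j+1}$, the vector $\mathcal D(u)(\mathbf e_1)$ maps to $\bar u$, so the obstruction is $\bar u\bmod\mathcal A$. Hence the two subschemes agree.

Apply the same argument to $X^\vee$. By (3.1), the $\sigma$-pullbacks of its two bundles are the annihilators of $\mathcal B$ and $\tau\mathcal A$. Hence $q\,m_S^{\mathcal Y}$ is the function $\beta$ on $(\Lambda^-)^\vee/(\Lambda^+)^\vee$, extended by zero. By (3.2) and Lemma 3.2,
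$$\widehat{m_S^{\mathcal Z}}=q^{-t-1-2a}\,\widehat\alpha=-q^{-t}m_S^{\mathcal Y}.$$
Both functions are even, so Fourier inversion gives $\delta(m_S)=0$. ∎

## 4. CM points

### 4.1. Recollections from $p$-adic Hodge theory

For a $p$-divisible group $H/O_C$, let $TH$ be its Tate module and $\widetilde H=\varprojlim_pH(O_C)$ its universal cover. The projection $\mathrm{pr}:\widetilde H\to H(O_C)$ is surjective with kernel $TH$.

(H1) The functor $H\mapsto(TH,\ \mathrm{Lie}(H)_C\subseteq TH\otimes C(-1))$ is an equivalence onto pairs consisting of a lattice and a subspace [SW, Theorem B]. The logarithm makes the generic fiber $H_\eta$ an $H[p^\infty]$-torsor over $\mathrm{Lie}(H)\otimes\mathbb G_a$.

(H2) The cover $\widetilde H$ is functorial for quasi-homomorphisms modulo $p$. So is the quasi-logarithm, which lifts $\log\circ\,\mathrm{pr}$ to the de Rham homology of $H$ over $C$. The quasi-logarithms of $TH$ span the Hodge filtration [SW, §3]. By Grothendieck–Messing theory, a quasi-homomorphism modulo $p$ that preserves Tate modules is therefore a homomorphism over $O_C$.

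(H3) The crystalline comparison theorem embeds $\widetilde H$ into $TH\otimes_{\mathbb Z_p}\mathbf B_e$, where $\mathbf B_e=\mathbf B_{\mathrm{cris}}^{\varphi=1}$. Quasi-homomorphisms modulo $p$ extend $\mathbf B_e$-linearly. Let $G$ be the Lubin–Tate group of a field $E$ with uniformizer $\varpi$ and residue cardinality $q_E$. Then $\widetilde G=\mathfrak m_{C^\flat}$. Up to a constant factor, its embedding is given in the Fargues–Fontaine ring of $E$ by
$$\ell(y)=\sum_{k\in\mathbb Z}\varpi^{-k}[y^{q_E^k}].$$
On this ring, the Gauss valuation $w(\sum[a_k]\varpi^k)=\min_k(v^\flat(a_k)+k)$ is multiplicative. Here $v^\flat$ is the valuation of $C^\flat$. See [FF, Chapters 1, 4 and 8].

(H4) The period map $\mathcal N_\eta\to\mathbb P^{n-1}$ records the quotient line $\mathrm{Lie}(X)_{1,C}$ of $\mathbb V\otimes_FC$. It is étale and equivariant. A classical point is in its image if and only if it is weakly admissible. Its fiber is then the set of vertex lattices of type $t$ in the hermitian space $\mathrm{Hom}_{O_F}(T\mathcal E,TX)[1/p]\cong V$. See [RZ, Chapter 5] and [Br].

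Fix a generator $\epsilon$ of $T\mathcal E$. For a point of $\mathcal N(O_C)$, evaluation at $\epsilon$ identifies the vertex lattice in (H4) with $T=TX$, and then $T(X^\vee)=T^\vee$. It also embeds $\mathbb V$ into $\widetilde X\subset T\otimes\mathbf B_e$.

This embedding respects the hermitian forms. Indeed, with either variable fixed, the duality pairing of $\widetilde X$ and $\widetilde{X^\vee}$ is induced by a quasi-homomorphism modulo $p$. By (H3), it is the $\mathbf B_e$-bilinear extension of the pairing of Tate modules.

### 4.2. Lifting special homomorphisms

Let $X$ be a framed module of signature $(n-1,1)$ over the integers $O'$ of a finite extension of $\breve F$. Let $\Lambda^\pm$ belong to its special fiber. Let $m(u)\in[0,\infty]$ be the valuation of the ideal defining the locus where $u$ is a homomorphism.

By (H1), the pair $(TX,\mathrm{Lie}(X)_{1,C})$ defines a *one-dimensional* $p$-divisible group $\mathcal G/O_C$. It has a map to $X$, which identifies
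$$\mathcal G_\eta=\log^{-1}(\mathrm{Lie}(X)_1\otimes\mathbb G_a)\subseteq X_\eta,$$
because both sides are torsors under the same group. For $x\in\mathcal G(O_C)$, let $v(x)$ be the valuation of a coordinate of $x$ if $x$ is in the identity component, and $0$ otherwise.

**Proposition 4.1.** *We have $\mathbb V\subseteq\widetilde{\mathcal G}$. Put $\nu(u)=v(\mathrm{pr}(u))$. There is a constant $\nu_0>0$ such that*
$$m=\max(\nu-\nu_0,0),\qquad\nu\ge\nu_0\ \text{ on }\Lambda^+.$$

*Proof.* **Step 1. A group of extensions.** For a scheme $S$ over $\mathrm{Spf}\,O'$, let $\mathcal K(S)$ be the set of isomorphism classes of extensions of modules
$$0\to X_S\to Y\to\mathcal E_S\to0$$
together with a quasi-homomorphism $r:Y\dashrightarrow X_S$ that is the identity on $X_S$. This is a group under Baer sum. Each $u\in\mathbb V$ defines a section $s_u=(X\times\mathcal E,(\mathrm{id},u))$. It vanishes exactly where $u$ is a homomorphism.

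The map $r$ gives a quasi-isogeny from $Y$ to $X\times\mathcal E$. In the corresponding Rapoport–Zink space, the conditions that $X\to Y$ and $Y\to\mathcal E$ are homomorphisms are closed, and exactness is then open. So $\mathcal K$ is a formal scheme, locally formally of finite type [RZ, Chapter 2].

To lift a point of $\mathcal K$ along a square-zero ideal $J$, one lifts the Hodge filtration of $Y$ compatibly with those of $X$ and $\mathcal E$. The lifts form a torsor under $\mathrm{Hom}_{O_F}(\mathrm{Fil}\,\mathcal E,J\otimes\mathrm{Lie}X)\cong J\otimes\mathrm{Lie}(X)_1$. Thus the completed local rings of $\mathcal K$ are isomorphic to $O'[[y]]$.

**Step 2. The identity component is a closed disc.** Let $x\in N_1$ satisfy $\tau x-x\in B$. Then $M$, $\mathbf e_1+x$ and $\mathbf e_0+\mathbf V^{-1}x$ span a lattice stable under $\mathbf F$ and $\mathbf V$, which defines a point of $\mathcal K$. This works over any perfect $\mathbb F$-algebra. For $x=u\in\mathbb V$ it gives $s_u$.

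With $b$ as in Lemma 3.1, write $\tau^db=\sum_{j<d}c_j\tau^jb$, and take $x\equiv\sum_{j<d}x_j\tau^jb$ modulo the span of $\Lambda^-$. The class of $\tau x-x$ is a multiple of $b$ exactly when
$$x_j=x_{j-1}^{q^2}+c_jx_{d-1}^{q^2}\qquad(0<j<d).$$
Over a perfect ring, these equations have a unique solution for each value of $x_{d-1}$. We obtain a map from the perfection of $\mathbb A^1$ to $\mathcal K_{\mathrm{red}}$ whose image contains the reductions of all $s_u$ with $u\in\Lambda^+$. It is not constant, since $\Lambda^+\ne\Lambda^-$.

Now $\mathcal K_{\mathrm{red}}$ is a smooth group of dimension at most one. Its identity component receives a nonconstant map from $\mathbb A^1$, so it is $\mathbb G_a$. By Step 1, $\mathcal K_{\mathrm{red}}$ is then the entire special fiber. So the identity component $\mathcal K^0$ is a smooth $\pi$-adic lift of $\mathbb A^1$. That is, $\mathcal K^0\cong\mathrm{Spf}\,O'\langle y\rangle$, with origin $y=0$. It contains $s_u$ for every $u\in\Lambda^+$.

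**Step 3. Embedding into $\mathcal G$.** If $\pi^jr$ is a homomorphism, it kills $X[\pi^j]$ and so induces a map $\mathcal E[\pi^j]\to X$. Evaluation at $\epsilon$ defines a homomorphism $\mathrm{ev}:\mathcal K_{O_C}\to X_{O_C}$, independent of $j$. On $O_C$-points it equals $\mathrm{pr}(r(\tilde\epsilon))$, where $\tilde\epsilon\in TY$ lifts $\epsilon$. In particular $\mathrm{ev}(s_u)=\mathrm{pr}(u)$.

The map $\mathrm{ev}$ is injective on $O_C$-points. Indeed, if $r(\tilde\epsilon)\in TX$, then $r(TY)\subseteq TX$, so $r$ is a homomorphism by (H2).

Again by (H2), $\log\mathrm{ev}(Y,r)$ lies in the image of the $F$-linear map $\mathrm{Fil}(\mathcal E)_C\to\mathrm{Lie}(X)_C$ induced by $r$ on de Rham homology. The structure embedding of $F$ does not occur in $\mathrm{Fil}(\mathcal E)_C$, so this image lies in $\mathrm{Lie}(X)_{1,C}$. Hence $\mathrm{ev}$ maps $\mathcal K_\eta$ into $\mathcal G_\eta$, and $\mathbb V\subseteq\widetilde{\mathcal G}$.

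On $\mathcal K^0$, the map $\mathrm{ev}$ is an injective analytic map from the closed unit disc to the open unit disc, fixing $0$. In characteristic zero such a map has Weierstrass degree one. So $v(\mathrm{ev}(y))=\nu_0+v(y)$ for some $\nu_0>0$, and the image is the whole disc $\{v\ge\nu_0\}$.

If $s_u\in\mathcal K^0$, this says $\nu(u)=\nu_0+m(u)$. Otherwise $m(u)=0$, and injectivity gives $\nu(u)<\nu_0$. ∎

### 4.3. The defect of a CM point

From now on, $g$ has separable characteristic polynomial and $R$ is an order. Write $K=F[g]=K_0\otimes_{F_0}F$, where $K_0=\prod_iK_{0,i}$ is fixed by the adjoint involution. Let $e_i$ and $f_i$ be the ramification index and inertia degree of the field $K_{0,i}$ over $F_0$. Let $I$ be the set of $i$ for which $K_i=K_{0,i}\otimes F$ is a field, that is, for which $f_i$ is odd. Absolute values on $K_0$ and $K_{0,i}$ are the normalized ones.

Put $\mathrm{Tr}=\mathrm{tr}_{K/F}(\vartheta\,\cdot)$, where $\vartheta$ generates the inverse different of $K_0/F_0$. On a hermitian $K$-module of rank one, define $\xi(u)\in K_0$ by $(au,u)=\mathrm{Tr}(a\xi(u))$ for all $a\in K$.

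For $i\in I$, write $\mathbb V=\mathbb V_i\oplus\mathbb V^i$ and $u=(u_i,u^i)$. Let $V_i$ be the hermitian $K_i$-line not isomorphic to $\mathbb V_i$, and put $V^{(i)}=V_i\oplus\mathbb V^i$. The valuations of $\xi$ on $V_i$ and on $\mathbb V_i$ have opposite parity. For a function $\phi$ on $V^{(i)}$, define a function on $\mathbb V$ by
$$H_i\phi(u)=\int_{V_i}\phi(x,u^i)\,\min\big(1,|\xi(x)/\xi(u_i)|\big)\,d^\times x.\tag{4.1}$$
The measure is $K_i^\times$-invariant and gives the nonzero $O_{K_i}^\times$-orbits volume one. When $i$ is fixed, we put $Q=q^{f_i}$ and let $\varpi$ be a uniformizer of $K_{0,i}$.

**Lemma 4.2.** *For a Schwartz function $\phi$, the function $H_i\phi$ is locally integrable and $\widehat{H_i\phi}=H_i\widehat\phi$.*

*Proof.* Only the $i$-th variable matters, and both sides depend only on the $O_{K_i}^\times$-average of $\phi$. So we may take $\phi=1_{B_k}$. Here $B_k$ is the lattice generated by a vector with $\mathrm{ord}_\varpi\xi=k$, which lies in $V_i$ or $\mathbb V_i$ according to the parity of $k$. By (4.1),
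$$H_i1_{B_k}=\sum_{l\not\equiv k\ (2)}\min(1,Q^{l-k})\,1_{B_l}.$$
Since $\widehat{1_{B_l}}=Q^{-l}1_{B_{-l}}$, the Fourier transform of this sum is $Q^{-k}H_i1_{B_{-k}}$. ∎

**Lemma 4.3.** *The points of $\mathrm{CM}(g)(O_C)$ correspond to triples $(i,\iota,T)$. Here $i\in I$, the map $\iota$ is one of the $e_if_i$ embeddings $K_i\to C$ that are conjugate-linear over $F$, and $T\subset V^{(i)}$ is a $g$-stable vertex lattice of type $t$. The Tate module of the point is $T$. In the generic fiber, $\widetilde\Gamma_g$ and $\widetilde\Delta$ meet transversally.*

*Proof.* We apply (H4). The eigenvalues of $g$ are distinct, so its fixed points on $\mathbb P^{n-1}$ are classical and transversal. They are indexed by the character $\iota:K\to C$ through which $K$ acts on $\mathrm{Lie}_1$. By isotropy, $K$ acts on $\mathrm{Fil}_0$ through $a\mapsto\iota(\bar a)$.

The filtered isocrystal splits according to the field factors of $K$. Each summand has rank one over its field, so it is semi-stable. Weak admissibility thus means that the Lie algebra of each summand has dimension half its relative height. This holds exactly when the two characters factor through the same field, that is, through $K_i$ for some $i\in I$.

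In that case the elements of $\mathbb V^i$ respect the Hodge filtration, so they lie in the rational Tate module. That space is not isomorphic to $\mathbb V$, so it is $V^{(i)}$. ∎

**Proposition 4.4.** *At the point $(i,\iota,T)$, we have $\nu=e_i^{-1}H_i1_T$.*

*Proof.* Choose an $O_{K_i}$-lattice $T_1\subset V_i$ and a lattice $T'\subset\mathbb V^i$ with $T_1\oplus T'\subseteq T$. By (H1), this inclusion defines an isogeny
$$G\times\mathbb V^i/T'\longrightarrow\mathcal G,\tag{4.2}$$
where $G$ is the Lubin–Tate group of $K_i$ with Tate module $T_1$. Both $V_i$ and $\mathbb V_i$ lie in $\widetilde G=\mathfrak m_{C^\flat}$. Recall that $v^\flat(\varpi y)=Q^2v^\flat(y)$, and that $v(\mathrm{pr}(y))=v^\flat(y)$ if $v^\flat(y)<v(\varpi)$.

**Step 1.** We claim that for nonzero $u\in\mathbb V_i$ and $x\in V_i$,
$$v^\flat(u)/v^\flat(x)=|\xi(x)/\xi(u)|.\tag{4.3}$$
Write $u=\rho x$ with $\rho\in K_i\otimes_{\mathbb Q_p}\mathbf B_e$. By §4.1, $\rho\bar\rho=\xi(u)/\xi(x)$.

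Now pass to the fraction field of the Fargues–Fontaine ring of $K_i$, where $\rho=\ell(u)/\ell(x)$. The $K_{0,i}$-linear $Q$-Frobenius $\varphi$ fixes $\mathbf B_e$ and conjugates $K_i$, so $\bar\rho=\varphi(\rho)$.

Put $h_0(a)=\min_k(Q^{2k}a-k)$ and $h(a)=h_0(a)+h_0(Qa)$. Then $w(\ell(y)\,\varphi\ell(y))=h(v^\flat(y))$, and hence
$$h(v^\flat(u))-h(v^\flat(x))=\mathrm{ord}_\varpi(\xi(u)/\xi(x)).$$
The function $h$ is strictly increasing and satisfies $h(Qa)=h(a)+1$. This proves (4.3). The ratio is an odd power of $Q$, so
$$v^\flat(u-x)=\min(v^\flat(u),v^\flat(x))=v^\flat(x)\min(1,|\xi(x)/\xi(u)|).\tag{4.4}$$

**Step 2.** Let $u\in\mathbb V$ with $u_i\ne0$. Replacing $T_1$ by $\varpi T_1$ divides $v^\flat$ by $Q^2$, so we may assume that $v^\flat(u_i)<v(\varpi)$. The pullback of the zero section along (4.2) is, as a divisor, the sum of the points of the kernel. Therefore
$$\nu(u)=\sum_{x\in T/(T_1\oplus T')}v(\mathrm{pr}(u_i-x_i))\,1_{T'}(u^i-x^i)=\int_{V_i}1_T(x,u^i)\,v^\flat(u_i-x)\,dx,$$
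where $\mathrm{vol}(T_1)=1$.

The measure $v^\flat(x)\,dx$ is $K_i^\times$-invariant. Nonzero $\varpi$-torsion points of $G$ have valuation $v(\varpi)/(Q^2-1)$, so the generators of $T_1$ have $v^\flat=v(\varpi)/(1-Q^{-2})$. They form a set of volume $1-Q^{-2}$. Hence $v^\flat(x)\,dx=e_i^{-1}d^\times x$, and (4.4) finishes the proof. ∎

For $z\in\mathrm{CM}(g)(O_C)$, let $m_z^{\mathcal Z}$ and $m_z^{\mathcal Y}$ be the functions $m$ of §4.2 for $X$ and for $X^\vee$.

**Theorem 4.5.** *For $z=(i,\iota,T)$, we have $\delta(m_z)=e_i^{-1}H_i1_T$.*

*Proof.* Let $\nu^{\mathcal Z}$ and $\nu^{\mathcal Y}$ be the functions $\nu$ for $X$ and $X^\vee$. Their Tate modules are $T$ and $T^\vee$, so Proposition 4.4 and Lemma 4.2 give $\nu^{\mathcal Z}=q^{-t}\widehat{\nu^{\mathcal Y}}$. By Proposition 4.1, $\nu^?=m_z^?+k^?$ with $k^?=\min(\nu^?,\nu_0^?)$. Hence
$$m_z^{\mathcal Z}-q^{-t}\widehat{k^{\mathcal Y}}=q^{-t}\widehat{m_z^{\mathcal Y}}-k^{\mathcal Z}.$$
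By (3.1), the functions $m_z^{\mathcal Z}$ and $m_z^{\mathcal Y}$ are supported on $\Lambda^-$ and $(\Lambda^+)^\vee$. By Proposition 4.1 and the ultrametric inequality, $k^{\mathcal Z}$ and $k^{\mathcal Y}$ are invariant under translation by $\Lambda^+$ and $(\Lambda^-)^\vee$.

So the left side is supported on $\Lambda^-$, while the right side is $\Lambda^+$-invariant. As $\Lambda^-\subsetneq\Lambda^+$, both vanish. Thus $\delta(m_z)=m_z^{\mathcal Z}+k^{\mathcal Z}=\nu^{\mathcal Z}$. ∎

### 4.4. The derived fixed locus

Let $\Pi$ be a torsion-free, discrete, cocompact subgroup of the norm-one group of $\prod_{i\notin I}K_i$. The $g$-stable lattices form finitely many $K^\times$-orbits. Hence those with $\Lambda\subseteq\Lambda^\vee\subseteq\pi^{-2}\Lambda$ form finitely many $\Pi$-orbits.

**Proposition 4.6.** *After replacing $\Pi$ by a subgroup of finite index, there is a $\Pi$-invariant sum $\sum n_SS$ of curves as in Theorem 3.3, finite modulo $\Pi$, such that for regular semi-simple $(g,u)$,*
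$$\widetilde{\mathrm{Int}}{}^?(g,u)=\sum_{z\in\mathrm{CM}(g)(O_C)}m_z^?(u)+\sum_Sn_S\,m_S^?(u).\tag{4.5}$$

*Proof.* **Step 1. Finiteness.** At a point of $\mathrm{CM}(g)(\mathbb F)$, the lattice $\Lambda=\Lambda^-$ is $g$-stable. By Lemma 3.1 for $X^\vee$ and (3.1), it satisfies $\Lambda\subseteq\Lambda^\vee\subseteq\pi^{-2}\Lambda$. The reduced locus where $\Lambda\otimes\mathcal E\to X$ is an isogeny is projective. Two such loci meet only if the sum of their lattices is integral. After shrinking $\Pi$, the quotient $\mathrm{CM}(g)/\Pi$ is therefore a noetherian formal scheme, and its vertical curves lift to projective curves in $\mathcal N$.

**Step 2. The support.** We claim that every map $\mathrm{Spf}\,\mathbb F[[x]]\to\mathrm{CM}(g)$ factors through $\mathcal N_{\mathrm{red}}$. The corresponding $X/\mathbb F[[x]]$ has an action of $R$. The idempotents of $K$ split its isocrystal into pieces of rank one over a field. Each piece is isoclinic at both points of $\mathrm{Spec}\,\mathbb F[[x]]$, with the same slope. So $X$ is isoclinic, and hence isogenous to a constant group [OZ, §3]. By rigidity, the framing extends to $\mathrm{Spec}\,\mathbb F[[x]]$. This proves the claim.

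Together with Lemma 4.3, it shows that the flat part $\mathrm{CM}^h$ of $\mathrm{CM}(g)$ is reduced and locally finite over $O_{\breve F}$, and that its ideal $\mathcal J$ is killed by an ideal of definition.

**Step 3. The cycle class.** We work in the Grothendieck group of coherent sheaves on $\mathrm{CM}(g)/\Pi$. The normal cone of $\mathrm{CM}(g)$ in $\widetilde\Gamma_g$ has dimension $n$. It lies in the normal bundle of $\widetilde\Delta$, which has rank $n-1$. Let $\mathcal C$ be its structure sheaf. The class of $\mathcal O_{\widetilde\Gamma_g}\otimes^{\mathbb L}\mathcal O_{\widetilde\Delta}$ is the derived restriction of $[\mathcal C]=[\mathcal{JC}]+[\mathcal C/\mathcal{JC}]$ to the zero section.

The first summand lives on a vector bundle over the scheme $\mathrm{CM}(g)_{\mathrm{red}}/\Pi$. Pullback of Chow groups to a vector bundle is surjective [Fu, Proposition 1.9]. So this summand is the pullback of a combination of curves and points, and it restricts to that combination.

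The second summand restricts to a class on $\mathrm{CM}^h$. Its generic multiplicities are one, by transversality.

Now intersect with $?(u)$. Points contribute zero, and a horizontal curve contributes the sum of $m_z^?(u)$ over its $O_C$-points. This gives (4.5). ∎

The sums (4.5) converge in $L^1_{\mathrm{loc}}$, and so do $N^{\mathcal Z}=\sum_T1_T$, $N^{\mathcal Y}=\sum_T1_{T^\vee}$ and $\sum_TH_i1_T$. Indeed, each consists of finitely many $\Pi$-orbits. Each term is bounded by a locally integrable function of the variables in $I$, times the indicator of a compact set $\Omega$ in the other variables. Finally, $\mathrm{vol}(\Omega\cap a\Omega)$ decays geometrically in $a\in\Pi$.

We may therefore take defects term by term. Theorems 3.3 and 4.5 and Lemma 4.3 give
$$\delta(\widetilde{\mathrm{Int}})=\sum_{i\in I}e_if_i\sum_{T\subset V^{(i)}}e_i^{-1}H_i1_T=\sum_{i\in I}f_i\,H_iN^{\mathcal Z}.\tag{4.6}$$

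## 5. Arithmetic transfer

### 5.1. The functional equation of orbital integrals

We keep $g$ and $K$. Let $W$ be a hermitian $K$-module of rank one.

**Proposition 5.1.**

1. *On $W$ we have $O_0^{\mathcal Z}=\pm q^{-t}\widehat{O_0^{\mathcal Y}}$. The sign is $+$ exactly when $W\cong V$ as a hermitian $F$-space.*
2. *If $O_0^{\mathcal Z}$ and $O_0^{\mathcal Y}$ vanish on $\mathbb V$, then $\delta(D)=\sum_{i\in I}f_i\,H_iO_0^{\mathcal Z}$.*

*Proof.* **Step 1. Mellin transforms.** For $\Phi\in L^2(K_0)$ and a unitary character $\chi$ of $K_0^\times$, put
$$\mathcal M\Phi(\chi)=\int_{K_0^\times}\Phi(\xi)\chi(\xi)|\xi|^{1/2}\,d^\times\xi.$$
We use Tate's functional equation $Z(\widehat\phi,\chi^{-1},1-s)=\boldsymbol\gamma(\chi,s)Z(\phi,\chi,s)$ on $K_0$, for the unramified character $\psi\circ\mathrm{Tr}$. Let $\eta(a)=(-1)^{\log_q|a|}$, which is the quadratic character of $K/K_0$. Put
$$c_s(\chi)=\boldsymbol\gamma\big(\chi,\tfrac{1-s}2\big)\,\boldsymbol\gamma\big(\eta\chi,\tfrac{1+s}2\big).$$
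Define an operator $\mathcal F$ on $L^2(K_0)$ by $\mathcal M(\mathcal F\Phi)(\chi^{-1})=c_0(\chi)\mathcal M\Phi(\chi)$. It is unitary, and symmetric for the bilinear pairing.

Since $K/K_0$ is unramified, $c_0(\chi)$ is the central gamma factor of $\chi\circ\mathrm{Nm}_{K/K_0}$ [Ta, §3]. For a Schwartz function $\phi$ on $W$, let $\phi_*\in L^2(K_0)$ be the density of the pushforward of $\phi\,du$ along $\xi$. Tate's equation on $K$ says that $(\widehat\phi)_*=\mathcal F\phi_*$. By duality, for every $\Phi\in L^2(K_0)$ the function $\Phi\circ\xi$ is locally integrable on $W$, and
$$\widehat{\Phi\circ\xi}=(\mathcal F\Phi)\circ\xi.\tag{5.1}$$

**Step 2. The equation for small $s$.** The map $a\mapsto au$ identifies $W$ with $K$ and $\sigma_u$ with conjugation. Chains become chains of $R_0$-lattices in $K_0$, where $R_0=R\cap K_0$. The conditions in $O_s^{\mathcal Z}$ become $1\in\Lambda$ and $\xi(u)\in\Lambda'^*$, where $*$ denotes the $\mathrm{Tr}$-dual.

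There are finitely many $K_0^\times$-orbits of chains. Let $\sum'$ be the sum over representatives, each weighted by the inverse volume of its stabilizer. Then
$$O_s^{\mathcal Z}(\xi)=\sum\nolimits'(-q^s)^{[\Lambda:R_0]}\int_{K_0^\times}1_\Lambda(a^{-1})\,1_{\Lambda'^*}(a\xi)\,\eta(a)|a|^s\,d^\times a.$$
The same formula holds for $O_s^{\mathcal Y}$ with $\Lambda$ and $\Lambda'$ interchanged.

Put $\Phi_s^{\mathcal Z}=|\xi|^{s/2}O_s^{\mathcal Z}$ and $\Phi_s^{\mathcal Y}=q^{-ts}|\xi|^{s/2}O_s^{\mathcal Y}$. For $|s|<1$, the function $|\xi|^{1/2}\Phi_s^?$ is a finite sum of convolutions of functions in $L^1\cap L^2(K_0^\times)$. So $\Phi_s^?$ lies in $L^2(K_0)$ and is holomorphic in $s$, and
$$\mathcal M\Phi_s^{\mathcal Z}(\chi)=\sum\nolimits'(-q^s)^{[\Lambda:R_0]}\,Z\big(1_\Lambda,\eta\chi,\tfrac{1-s}2\big)\,Z\big(1_{\Lambda'^*},\chi,\tfrac{1+s}2\big).$$
Apply Tate's equation to both factors, and use $\mathrm{vol}(\Lambda')\,\mathrm{vol}(\Lambda^*)=q^t$. We obtain
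$$(-q)^t\,\mathcal M\Phi_s^{\mathcal Z}(\chi^{-1})=c_s(\chi)\,\mathcal M(\eta\Phi_s^{\mathcal Y})(\chi).\tag{5.2}$$
On $W$, the function $\eta\circ\xi$ is the constant $(-1)^{v(\det W)}$. It equals $(-1)^t$ exactly when $W\cong V$. So (1) follows from (5.1) and (5.2) at $s=0$.

**Step 3. Differentiation.** The $i$-th factor of $c_s(\chi)$ has derivative zero at $s=0$ if $i\notin I$, because $\eta_i=1$. The same holds if $\chi_i$ is ramified, because $\chi_i$ and $\eta_i\chi_i$ have the same conductor.

In the remaining case, put $z_i=\chi_i(\varpi)$. Then $\boldsymbol\gamma(\chi_i,s)=(1-z_iQ^{-s})/(1-z_i^{-1}Q^{s-1})$. Its logarithmic derivative at $1/2$ is $\log Q\sum_{k\ne0}Q^{-|k|/2}z_i^k$. Twisting by $\eta_i$ replaces $z_i$ by $-z_i$. Hence
$$-\frac1{\log q}\frac d{ds}\Big|_{s=0}\log c_s(\chi)=\sum_{i\in I,\ \chi_i\text{ unramified}}f_i\sum_{k\text{ odd}}q^{-f_i|k|/2}z_i^k.$$
This expression is invariant under $\chi\mapsto\chi^{-1}$. It is the Mellin multiplier of the operator
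$$H\Phi(\xi)=\sum_{i\in I}f_i\int_{a\in K_{0,i}^\times,\ \eta(a)=-1}\Phi(a\xi)\min(1,|a|)\,d^\times a,$$
where the units have volume one. By (4.1), we have $(H\Phi)\circ\xi=\sum_if_iH_i(\Phi\circ\xi)$ on $\mathbb V$.

Differentiating (5.2) at $s=0$ now gives
$$\dot\Phi^{\mathcal Z}+\log q\cdot H\Phi_0^{\mathcal Z}=(-q)^{-t}\mathcal F(\eta\dot\Phi^{\mathcal Y}).$$
On $\mathbb V$ we have $\eta\circ\xi=-(-1)^t$. By the assumption in (2), we also have $\dot\Phi^?\circ\xi=-\log q\cdot D^?$. So (2) follows from (5.1). ∎

### 5.2. Proof of Theorem 1.1

The following uncertainty principle is the one used in [BP] and [LZ].

**Lemma 5.2.** *Let $\Psi,\Psi'$ be locally integrable functions on a nonzero hermitian space, with $\Psi=c\,\widehat{\Psi'}$ and $c\ne0$. Suppose that $\Psi$ vanishes where $v((u,u))\le0$ and that $\Psi'$ vanishes where $v((u,u))\le-1$. Then both vanish almost everywhere.*

*Proof.* Consider the Weil representation of $\mathrm{SL}_2(F_0)$ on distributions. The upper unipotent element $n(b)$ acts by multiplication with $\psi(b(u,u))$, and the Weyl element by a multiple of the Fourier transform. So $\Psi$ is fixed by $n(\pi^{-1}O_{F_0})$ and by the lower unipotent matrices with entries in $O_{F_0}$. These generate $\mathrm{SL}_2(F_0)$. Hence $\Psi$ is fixed by every $n(b)$. It is then supported on the null cone, which has measure zero. ∎

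*Proof of Theorem 2.1.* We argue by induction on $n$. All quantities are locally constant on the regular semi-simple set, by (G3) and by their definitions. So we may assume that $g$ has separable characteristic polynomial, and it suffices to treat almost all $u$. If $R$ is not an order, then everything vanishes, so assume that it is.

**Step 1.** Put $\Psi^?=O_0^?-N^?$ on $W$. If $W\cong V$, then $N^{\mathcal Z}=q^{-t}\widehat{N^{\mathcal Y}}$, since $1_T=q^{-t}\widehat{1_{T^\vee}}$ for each $T$. Otherwise $N^?=0$. By Proposition 5.1 (1), we have $\Psi^{\mathcal Z}=\pm q^{-t}\widehat{\Psi^{\mathcal Y}}$ in both cases. Proposition 2.3 supplies the support conditions of Lemma 5.2. Hence $\Psi^?=0$, which proves (1).

**Step 2.** Put $\Psi^?=D^?-\widetilde{\mathrm{Int}}{}^?$ on $\mathbb V$. By Step 1, Proposition 5.1 (2) and (4.6),
$$\delta(D)=\sum_{i\in I}f_i\,H_iN^{\mathcal Z}=\delta(\widetilde{\mathrm{Int}}).$$
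So $\Psi^{\mathcal Z}=-q^{-t}\widehat{\Psi^{\mathcal Y}}$. Proposition 2.3 and Lemma 5.2 again give $\Psi^?=0$. This proves (2), and with it Theorem 1.1. ∎
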